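\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathrm{k}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Automorphisms of acyclic cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all automorphisms of an acyclic cluster algebra of arbitrary rank, over an arbitrary field, and decide when two such algebras are isomorphic.
\end{abstract}

\maketitle

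\section{Introduction}
\subsection{Definition of $\calC(B)$}
Let $B=(b_{ij})$ be a skew-symmetrizable $n\times n$ integer matrix. We assume that $B$ is \emph{acyclic}, so that its indices can be numbered with $b_{ij}\ge 0$ for $i<j$, and that \emph{no column of $B$ is zero}. Let $\calC(B)\subset\Q(y_1,\dots,y_n)$ be the cluster algebra of $B$ without frozen variables. For integers $s\equiv i$ and $t\equiv j \pmod n$, put $c_{st}=|b_{ij}|$. Successive mutations at sources and at sinks give cluster variables $y_t$, $t\in\Z$, with
\begin{equation}\label{fr}
y_ty_{t+n}=1+m_t,\qquad m_t=\prod_{t<s<t+n}y_s^{c_{st}}.
\end{equation}
For $n=2$ we obtain the algebras $\calC(a,b)$ of \cite{BD}. In higher rank there are usually many cluster variables besides the $y_t$.

\subsection{The cluster automorphisms $\sigma_\pi$}
Let $\Z B$ be the quiver with vertex set $\Z$ and an arrow $t\to s$ whenever $t<s<t+n$ and $c_{st}\ne0$. Its connected components correspond to the indecomposable blocks of $B$. A component is of \emph{finite}, \emph{affine} or \emph{indefinite type} according to the type of the Cartan matrix $(2\delta_{ij}-c_{ij})$ of its block.

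Let $B'$ be a second such matrix of size $n$. An \emph{isomorphism} $\pi\colon\Z B'\to\Z B$ is a bijection of $\Z$ with $c_{\pi(s)\pi(t)}=c'_{st}$ which, on each component, either preserves the arrows and satisfies $\pi(t+n)=\pi(t)+n$, or reverses the arrows and satisfies $\pi(t+n)=\pi(t)-n$.

A \emph{slice} is a set of representatives of $\Z/n\Z$ in which any two elements $s,t$ with $c_{st}\neq0$ are joined by an arrow. Replacing the least element $t$ of a slice by $t+n$ gives another slice, and repeating this leads to an interval. Reading these steps backwards as mutations at sinks, we see that the variables indexed by a slice form a cluster. Its exchange matrix has entries $\pm c_{st}$, with signs given by the arrows. Hence every $\pi$ induces an isomorphism
$$\sigma_\pi\colon\calC(B')\to\calC(B),\qquad y'_t\mapsto y_{\pi(t)}.$$
For $B'=B$ the $\sigma_\pi$ form a group $G_B$. It is isomorphic to $\Aut(\Z B)$ if no component is of finite type (see Lemma~\ref{Lem:pos}).

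\subsection{The results}
Let $\kk$ be any field. The group
$$\mu_B=\Big\{\lambda\in(\kk^*)^n \ \Big|\ \prod_i\lambda_i^{b_{ij}}=1\text{ for all }j\Big\}$$
acts on $\calC(B)\otimes\kk$ by $y_i\mapsto\lambda_iy_i$, $1\le i\le n$.

\begin{theorem}\label{Thm:Aut}
The group of $\kk$-algebra automorphisms of $\calC(B)\otimes\kk$ is
$$\Aut(\calC(B)\otimes\kk)=\mu_B\rtimes G_B.$$
The same formula gives $\Aut(\calC(B))$, with $\kk^*$ replaced by $\{\pm1\}$.
\end{theorem}

For example, in type $A_n$, $n\ge2$, the group is the dihedral group $D_{2n+6}$ of order $2n+6$ if $n$ is even, and $\kk^*\rtimes D_{2n+6}$ if $n$ is odd. Theorem~\ref{Thm:Aut} is a consequence of the next statement, which allows frozen variables.

\begin{theorem}\label{Thm:Iso}
Let $\calA$, $\calA'$ be cluster algebras of geometric type over $\kk$, with all frozen variables inverted, whose initial exchange matrices have principal parts $B$, $B'$ as above. For every isomorphism of $\kk$-algebras $\varphi\colon\calA'\to\calA$ there are an isomorphism $\pi\colon\Z B'\to\Z B$ and units $u_t\in\calA^*$ such that
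$$\varphi(y'_t)=u_t\,y_{\pi(t)}\qquad(t\in\Z).$$
Moreover, $\varphi$ sends every cluster to a cluster, up to units.
\end{theorem}

In particular, the ring $\calC(B)\otimes\kk$ determines $B$ up to mutations and the signs of its blocks (Corollary~\ref{Cor:Iso}). A different and shorter argument treats a large family of algebras which need not be acyclic.

\begin{theorem}\label{Thm:Surf}
Suppose that $\kk$ has characteristic $0$. Let $U$ be the upper cluster algebra over $\kk$, with frozen variables inverted, of an extended exchange matrix of full rank. Assume that the principal part of this matrix comes from a triangulation of a connected marked surface, other than a closed surface with one puncture. If a localization $U[1/f]$ is a Laurent polynomial ring over $\kk$, then it is the Laurent polynomial ring of a cluster. Consequently, every automorphism of $U$ sends clusters to clusters, up to units.
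\end{theorem}

Blanc and Dolgachev \cite{BD} proved Theorem~\ref{Thm:Aut} and Corollary~\ref{Cor:Iso} for $n=2$ and $b_{12}b_{21}\ne0$ in $\kk$, by factoring birational maps between surfaces completed by a cycle of rational curves. In higher rank, the earlier work known to us concerns automorphisms that are assumed to respect the cluster structure. These are the cluster automorphisms \cite{ASS,CZ}, the group $\mu_B$ \cite{LS}, and the quasi-automorphisms \cite{Fraser}. In particular, the description of cluster automorphisms by symmetries of $\Z B$ goes back to \cite{ASS}. The new point is that there are no other automorphisms.

We use no compactification. Two acyclic cluster structures on one algebra have the same tropical space (Section~\ref{Sec:deg}) and the same $2$-forms on it, up to scalars (Section~\ref{Sec:form}). This gives a reciprocity law, which forces them to share a variable: see Proposition~\ref{Prop:tame} for the finite and affine types and Proposition~\ref{Prop:wild} for the indefinite type. Proposition~\ref{Prop:spread} then matches all the $y_t$.

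Several ingredients have known models. That the tropical space depends only on the volume form is a principle of \cite{GHK}. The $2$-form and its lift to $K_2$ come from \cite{GSV,FG}, and its uniqueness is parallel to the computation of $H^2$ in \cite{LS}. The solutions of \eqref{trop} below are the tropical friezes of \cite{Guo,CSL}. Our reciprocity law is an analogue, for two cluster structures, of the theta reciprocity of \cite{CMMM}, and the proof of Theorem~\ref{Thm:Surf} uses an easy case of the valuative independence studied there.

\begin{remark}
The side conditions in Theorem~\ref{Thm:Iso} are needed. For $B=0$ and $\kk=\Q$ we get a Laurent polynomial ring, on which $\mathrm{GL}_n(\Z)$ acts. With a non-inverted frozen variable $f$, the relation $yy^*=1+f$ gives a polynomial ring in two variables. We do not settle the case of arbitrary non-acyclic matrices. Zhou \cite{Zhou} has found a cluster variety with two inequivalent cluster structures, so some hypothesis is to be expected there.
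\end{remark}

\section{Degree functions}\label{Sec:deg}
Let $\calA$ be as in Theorem~\ref{Thm:Iso}, let $R\subset\calA$ be the Laurent polynomial ring in the frozen variables, and let $K$ be an algebraically closed field containing $R$. We work with $A=\calA\otimes_RK$, and write $f\sim g$ if $f/g\in K^*$. The relations \eqref{fr} become
$$y_ty_{t+n}\sim1+\kappa_tm_t,\qquad\kappa_t\in K^*.$$
The algebra $A$ lies in the Laurent polynomial ring of every cluster, in particular in $L_t=K[y_t^{\pm1},\dots,y_{t+n-1}^{\pm1}]$. Let $F$ be its field of fractions.

Write the initial exchange relations as $y_iy_i^*=P_i$. Then $P_i$ is a monomial times $1+\hat y_i$, where $\hat y_i=\gamma_i\prod_jy_j^{b_{ji}}$ and $\gamma_i$ is a Laurent monomial in the frozen variables. Note that $y_1^*=y_{n+1}$. By \cite[Theorem 1.20 and Corollary 1.21]{BFZ}, the \emph{standard monomials}
$$y[e]=\prod_{i=1}^ny_i^{[e_i]_+}(y_i^*)^{[-e_i]_+},\qquad e\in\Z^n,$$
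form a basis of $A$; here $[a]_+=\max(a,0)$. All this, and the next lemma, applies equally to each acyclic cluster $(y_t,\dots,y_{t+n-1})$.

\begin{lemma}\label{Lem:basic}
\begin{enumerate}
\item If $f=\sum\lambda_ey[e]\neq0$, the least exponent of $y_1$ in the Laurent expansion of $f$ is $\min\{e_1\mid\lambda_e\ne0\}$.
\item A Laurent monomial in $y_1,\dots,y_n$ which lies in $A$ has non-negative exponents.
\item Let $\nu$ be a valuation of $F/K$ which is non-negative on $A$, and suppose $\nu(y_i)>0$, $1\le i\le n$. Then $\nu(y_j)=0$ whenever $b_{ji}\ne0$, and $\hat y_i$ has residue $-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The lexicographically smallest monomial of $P_i$ involves only variables $y_j$ with $j>i$. So the smallest exponent vector of $y[e]$ determines $e$, and its first entry is $e_1$. These smallest terms cannot cancel.

(2) The monomial remains a Laurent polynomial after substituting $y_i=P_i/y_i^*$, and $P_i$ is not a monomial.

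(3) Suppose that $\nu(y_i),\nu(y_j)>0$ with $i<j$ and $b_{ji}\ne0$, and take $i$ minimal. Both $P_i$ and its monomial containing $y_j$ have positive valuation, hence so does its other monomial. This one involves only neighbours $r<i$ of $i$, contradicting minimality. The last assertion now follows from $\nu(P_i)>0$.
\end{proof}

Let $L$ be a Laurent polynomial ring over a field, in variables $z_1,\dots,z_n$. Each $a\in\R^n$ defines a \emph{degree function} $p$ of $L$. For $0\neq f\in L$, the number $p(f)$ is the maximum of $\langle a,u\rangle$ over the monomials $z^u$ of $f$, and $p(f/g)=p(f)-p(g)$. We call $p$ \emph{generic} if the $a_i$ are linearly independent over $\Q$. In that case every non-zero rational function has a unique leading monomial. Put $\Omega_L=d\log z_1\wedge\dots\wedge d\log z_n$.

\begin{lemma}\label{Lem:tori}
Let $L$, $L'$ be Laurent polynomial rings over the same field, such that $L$, $L'$ and $L\cap L'$ have the same field of fractions. If $\Omega_L$ is regular on $\Spec L'$, then $L$ and $L'$ have the same degree functions, and the same generic ones.
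\end{lemma}
\begin{proof}
Write $\Omega_L=J\,\Omega_{L'}$, with $0\ne J\in L'$. Let $p$ be a generic degree function of $L'$, and let $u_i$ be the leading exponent of $z_i$. The derivations $z'_j\,\partial/\partial z'_j$ do not increase $p$, so
$$J=\det(u_1,\dots,u_n)+g\qquad\text{with } g=0 \text{ or } p(g)<0.$$
Thus $p(J)\le0$ for all generic $p$, which means that $J$ is constant. Then $g=0$ and $\det(u_1,\dots,u_n)\ne0$. The numbers $p(z_i)$ are therefore independent over $\Q$, and $p$ is a generic degree function of $L$. For $f\in L\cap L'$, the degree of $f$ is continuous in the weights, in both rings. Passing to the limit, every degree function of $L'$ is one of $L$. Since $J$ is constant, we may exchange $L$ and $L'$.
\end{proof}

\emph{From here until the end of Proposition~\ref{Prop:spread}, we suppose that $A$ carries a second structure of the same kind,} possibly equal to the first. Its data are marked by primes.

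\begin{proposition}\label{Prop:trop}
All the rings $L_t$ and $L'_s$ have the same set $\calT$ of degree functions, and the same generic ones.
\end{proposition}
\begin{proof}
It suffices to show that $\Omega_{L_1}$ has no pole along a prime divisor $D$ of $\Spec L'_s$. This is clear if none of $y_1,\dots,y_n$ vanishes on $D$. Suppose that $y_i$ does. Write $\hat y_i\sim w^r$, where $w$ belongs to a basis $w,w_2,\dots,w_n$ of the group of Laurent monomials. By Lemma~\ref{Lem:basic}(3), $w$ restricts on $D$ to a constant $\lambda\in K^*$. Now
$$\Omega_{L_1}=\pm\frac{w-\lambda}{w}\,d\log(w-\lambda)\wedge d\log w_2\wedge\dots\wedge d\log w_n,$$
and a product of logarithmic differentials has at most a simple pole along $D$.
\end{proof}

Define $a_t\colon\calT\to\R$ by $a_t(p)=p(y_t)$. The functions $a_t,\dots,a_{t+n-1}$ identify $\calT$ with $\R^n$; we call this the \emph{chart} $L_t$. For $f\in A$, the function $p\mapsto p(f)$ is a maximum of finitely many linear forms in every chart $L_t$ or $L'_s$. The changes of chart are piecewise linear homeomorphisms, and they are linear isomorphisms near each generic point. We have
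\begin{equation}\label{trop}
a_t+a_{t+n}=\Big[\sum_{t<s<t+n}c_{st}a_s\Big]_+.
\end{equation}
Let $v_t\in\calT$ be the point $(-1,0,\dots,0)$ of the chart $L_t$. By \eqref{trop},
$$v_t(y_t)=-1,\qquad v_t(y_r)=0\ \text{ for } 0<|r-t|<n,\qquad v_t(y_{t\pm n})=1.$$
So $v_{t+n}$ is the point $(1,0,\dots,0)$ of the chart $L_t$. The exponents of $y_t$ in an element $f\in L_t$ therefore range from $-v_t(f)$ to $v_{t+n}(f)$.

\begin{lemma}\label{Lem:common}
If $v_t(y'_s)<0$, then $y'_s\sim y_t$. If $y'_s\sim y_t$, then $v'_s=v_t$.
\end{lemma}
\begin{proof}
If $v_t(y'_s)<0$, then $y'_s=y_tf$ with $f\in A$, by Lemma~\ref{Lem:basic}(1). Both factors are units of $L'_s$. By Lemma~\ref{Lem:basic}(2) they are monomials with non-negative exponents, so $y_t\sim y'_s$.

Suppose now that $y'_s\sim y_t$. Let $z=y'_j$ with $s<j<s+n$; we must show that $N=v_t(z)$ is zero. The first part gives $N\ge0$. If $N>0$, the expansion in standard monomials gives $z=y_{t+n}^Ng+g_1$, with $g,g_1\in A$, $v_t(g)=0$, and $g_1=0$ or $v_t(g_1)<N$. Hence
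$$p(z)=Na_{t+n}(p)+p(g)\qquad\text{for $p$ near $v_t$}.$$
In the chart $L'_s$ the left side is linear and both terms on the right are convex. So $a_{t+n}$ is affine near $v_t$ in this chart. The function $a_t=a'_s$ is linear there too. Thus $a_t+a_{t+n}=[p(m_t)]_+$ is affine near $v_t$, non-negative, and zero at $v_t$. It must vanish near $v_t$. This is absurd, because in the chart $L_t$ the function $p(m_t)$ is a non-zero linear form vanishing at $v_t$.
\end{proof}

\section{An invariant $2$-form}\label{Sec:form}
Choose positive rational numbers $\varepsilon_t=\varepsilon_{t+n}$ with $\varepsilon_tc_{st}=\varepsilon_sc_{ts}$, and put
$$h_t(p)=\varepsilon_t\,p(m_t)=\varepsilon_t\sum_{t<s<t+n}c_{st}a_s(p).$$
For a component $\Gamma\subset\Z$ of $\Z B$, consider in the chart $L_t$ the constant form
$$\omega_\Gamma=\sum_{\substack{t\le r<s<t+n\\ r,s\in\Gamma}}\varepsilon_rc_{sr}\,da_r\wedge da_s.$$
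At generic points it does not depend on $t$. Indeed, for $t\in\Gamma$, passing to $L_{t+1}$ replaces the term $da_t\wedge dh_t$ by $dh_t\wedge da_{t+n}$, and these agree by \eqref{trop}. Let $\partial_t$ be the vector field $\partial/\partial a_t$ of the chart $L_t$. Then
\begin{equation}\label{ham}
\omega_\Gamma(\partial_t,\cdot)=dh_t\qquad(t\in\Gamma).
\end{equation}

To compare the two structures in any characteristic, we use Milnor's group $K_2$. Groups of symbols and their tame symbols are tensored with $\Q$.

\begin{lemma}\label{Lem:K2}
Let $L=K[z_1^{\pm1},\dots,z_n^{\pm1}]$ have field of fractions $F$. If $W\in K_2(F)\otimes\Q$ has trivial tame symbol along every prime divisor of $\Spec L$, then $W$ is a linear combination of symbols $\{f,g\}$ with $f,g\in L^*$.
\end{lemma}
\begin{proof}
Let $E=K(z_1,\dots,z_{n-1})$. By \cite[Theorem 2.3]{Milnor}, the common kernel of the tame symbols at the primes of $E[z_n]$ is $K_2(E)$. Hence $W=\{z_n,u\}+W_1$, with $u\in E^*\otimes\Q$ and $W_1\in K_2(E)\otimes\Q$. Let $D$ be a prime divisor of the torus with coordinates $z_1,\dots,z_{n-1}$. The tame symbol of $W$ along $D\times\mathbb{G}_m$ is $z_n^{\pm\mathrm{ord}_D(u)}$ times that of $W_1$ along $D$. Both factors must be trivial. So $u$ is a monomial, and induction applies to $W_1$.
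\end{proof}

\begin{proposition}\label{Prop:form}
There is a bijection $\Gamma\mapsto\Gamma'$ between the components of $\Z B$ and of $\Z B'$ such that $\omega_\Gamma$ is a non-zero rational multiple of $\omega'_{\Gamma'}$.
\end{proposition}
\begin{proof}
With all indices in $\Gamma\cap[1,n]$, put
$$W=\sum_{r<s}\varepsilon_rc_{sr}\{y_r,y_s\}-\sum_i\varepsilon_i\{y_i,\gamma_i\}.$$
The terms involving a given $y_i$ add up to $-\varepsilon_i\{y_i,\hat y_i\}$. By Lemma~\ref{Lem:basic}(3), $W$ has trivial tame symbol at every discrete valuation of $F/K$ which is non-negative on $A$. Lemma~\ref{Lem:K2}, applied to $L'_1$, gives
$$W=\sum_{r<s}w_{rs}\{y'_r,y'_s\}+\sum_r\{y'_r,\lambda_r\}+W_0,$$
where $(w_{rs})$ is a skew-symmetric rational $n\times n$ matrix, $\lambda_r\in K^*\otimes\Q$, and $W_0$ comes from $K_2(K)\otimes\Q$.

Fix $r$. In the torus obtained from $\Spec L'_1$ by mutation at $r$, take a component $D$ of $\{\hat y'_r=-1\}$. Among $y'_1,\dots,y'_n$, only $y'_r$ vanishes on $D$. The tame symbol of $W$ along $D$ is trivial, so a positive power of $\prod_s(y'_s)^{w_{rs}}$ is constant on $D$. Hence $w_{rs}=-\theta_r\varepsilon'_rb'_{sr}$ for some $\theta_r\in\Q$ and all $s$. Skew-symmetry shows that $\theta_r$ is constant on each block of $B'$.

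Let $p$ be generic, and let $u(f)\in\Z^n$ be the leading exponent of $f\in F^*$ with respect to $L'_1$. The rule $\{f,g\}\mapsto u(f)\wedge u(g)$ respects the Steinberg relation, since either $u(f)=0$, or $u(1-f)=0$, or $u(f)=u(1-f)$. Also, $u(y_r)$ is the differential of $a_r$ at $p$. Applying this rule to both expressions for $W$ gives $\omega_\Gamma=\sum_{r<s} w_{rs}\,da'_r\wedge da'_s$. This is a linear combination of the forms $\omega'_{\Gamma'}$, with coefficients independent of $p$.

By symmetry, the two families of forms are bases of the same vector space. A combination of the $\omega_\Gamma$ has non-maximal rank exactly when one of its coefficients is zero. So the two bases have the same coordinate hyperplanes, and agree up to order and scalars.
\end{proof}

Fix corresponding components $\Gamma$ and $\Gamma'$. Renumbering $y'_s$ as $y'_{-s}$ gives the sequence attached to the opposite exchange matrix, and changes the sign of $\omega'_{\Gamma'}$. We may also rescale the $\varepsilon'_s$. \emph{We therefore assume that $\omega_\Gamma=\omega'_{\Gamma'}$}, and denote this form by $\omega$.

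\begin{proposition}[Reciprocity]\label{Prop:rec}
For $t\in\Gamma$ and $s\in\Gamma'$,
$$h_t(v'_{s+n})=h'_s(v_t),\qquad h_t(v'_s)=h'_s(v_{t+n}).$$
In particular, $h_{t+n}(v'_{s+n})=h_t(v'_s)$.
\end{proposition}
\begin{proof}
By \eqref{ham}, at every generic point we have
$$\partial'_sh_t=\omega(\partial_t,\partial'_s)=-\partial_th'_s.$$
The value of $\partial_th'_s$ at $p$ is $\varepsilon'_s$ times the exponent of $y_t$ in the leading monomial of $m'_s\in L_t$. As $p$ varies, its minimum is $-h'_s(v_t)$ and its maximum is $h'_s(v_{t+n})$. In the same way, $\partial'_sh_t$ has minimum $-h_t(v'_s)$ and maximum $h_t(v'_{s+n})$. Comparing the extreme values gives the result.
\end{proof}

\section{Components of finite and affine type}
Our goal in this section and the next is to contradict the assumption
\begin{equation}\label{no}
y'_s\not\sim y_t\qquad\text{for all }s\in\Gamma',\ t\in\Gamma.
\end{equation}

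Let $V$ be the space of \emph{additive} functions $x\colon\Gamma\to\R$, that is, those with
$$x(t)+x(t+n)=\sum_{t<s<t+n}c_{st}\,x(s)\qquad(t\in\Gamma).$$
Such a function is freely determined by its values on $\Gamma\cap[t,t+n-1]$. For $t\in\Gamma$, moving this interval by one step is a simple reflection for the Cartan matrix of the block. So the shift $(\tau x)(t)=x(t-n)$ is a Coxeter transformation. The formula for $\omega_\Gamma$ defines a $\tau$-invariant skew form $\omega$ on $V$, the same for all intervals.

For $t\in\Gamma$, let $e_t\in V$ take the value $1$ at $t$ and the value $0$ strictly between $t$ and $t+n$. The $e_t$ span $V$, and
\begin{equation}\label{et}
\tau e_t=e_{t+n},\qquad\omega(e_t,x)=\varepsilon_t\sum_{t<s<t+n}c_{st}\,x(s).
\end{equation}

\begin{lemma}\label{Lem:pos}
Suppose that $\Gamma$ is not of finite type, and let $r,t\in\Gamma$. Then $e_t(r)\ge0$ for $r<t+n$, and $e_t(r)\le0$ for $r>t$. For $r<t$ we have $v_t(y_r)=e_{t-n}(r)\ge0$; in particular, $y_r\not\sim y_t$.
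\end{lemma}
\begin{proof}
In an infinite irreducible Coxeter group, all powers of a Coxeter word are reduced \cite{Speyer}. So the successive reflections take a simple root to positive roots. Apply this to $e_t$ going backwards, and to $-e_t$ going forwards, to get the first assertion. The functions $r\mapsto v_t(y_r)$ and $e_{t-n}$ agree on $\Gamma\cap[t-n,t]$. By \eqref{trop} and descending induction, they agree for all $r\le t$.
\end{proof}

For $p\in\calT$, let $\bar p\in V$ be the additive function which agrees with $t\mapsto p(y_t)$ on $\Gamma\cap[1,n]$. The map $p\mapsto\bar p$ is linear and surjective in the chart $L_1$, and it is compatible with $\omega$. If $p(y_t)\ge0$ for all $t\in\Gamma$, or if $\bar p\ge0$, then \eqref{trop} gives $\bar p(t)=p(y_t)$ and $h_t(p)=\omega(e_t,\bar p)$ for all $t\in\Gamma$.

For $r\in\Gamma'$ we have $dh'_r=\omega(\partial'_r,\cdot)$. Hence $h'_r(p)$ depends only on the class of $\bar p$ modulo $\ker\omega$. We also regard $h'_r$ as a convex function on $V$.

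\begin{lemma}\label{Lem:reg}
Assume \eqref{no}, fix $s\in\Gamma'$, and put $\xi(t)=v'_s(y_t)$ for $t\in\Gamma$. Then $\xi\in V$, $\xi\ge0$, and
$$h'_r(v'_{s+kn})=h'_r(\tau^k\xi)\qquad(r\in\Gamma',\ k\in\Z).$$
\end{lemma}
\begin{proof}
Let $p=v'_{s+kn}$. By Lemma~\ref{Lem:common}, with the two structures exchanged, $p(y_t)\ge0$ for all $t\in\Gamma$. The case $k=0$ gives the first two assertions. By Proposition~\ref{Prop:rec},
$$\omega(e_t,\bar p)=h_t(v'_{s+kn})=h_{t-kn}(v'_s)=\omega(e_{t-kn},\xi)=\omega(e_t,\tau^k\xi).$$
So $\bar p-\tau^k\xi\in\ker\omega$.
\end{proof}

\begin{proposition}\label{Prop:tame}
Assumption \eqref{no} fails if $\Gamma$ is of finite type, or if $\Gamma$ is of affine type and $\Gamma'$ is not of finite type.
\end{proposition}
\begin{proof}
Assume \eqref{no}, and choose an arrow $r\to s$ in $\Gamma'$. Then
$$h'_r(\xi)=h'_r(v'_s)=-\varepsilon'_rc'_{sr}<0.$$
In finite type, $\tau$ has finite order and no non-zero fixed vector. The non-negative functions $\tau^k\xi$ then sum to zero over a period. So $\xi=0$, a contradiction.

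In affine type, $(\tau^N-1)^2=0$ for some $N>0$. The functions $\tau^{kN}\xi=\xi+k(\tau^N\xi-\xi)$ are non-negative for all $k\in\Z$, so $\tau^N\xi=\xi$. Lemma~\ref{Lem:reg} gives $h'_r(v'_{s+Nn})<0$. But all the variables of $m'_r$ have index less than $s+Nn$, which contradicts Lemma~\ref{Lem:pos} for $\Gamma'$.
\end{proof}

\section{Components of indefinite type}
Suppose that $\Gamma$ is of indefinite type. By Ringel's theorem \cite{Ringel}, the spectral radius $\rho$ of $\tau$ is greater than $1$, it is a simple eigenvalue, and all other eigenvalues have smaller modulus. The same holds for $\tau^{-1}$, which has the same characteristic polynomial. So there are eigenvectors $x^\pm\in V$ of $\tau$, with eigenvalues $\rho^{\pm1}$, and non-zero linear forms $\alpha_\pm$ such that
$$\lim_{k\to+\infty}\rho^{-k}\tau^{\pm k}x=\alpha_\pm(x)\,x^\pm\qquad(x\in V).$$

\begin{lemma}\label{Lem:eigen}
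We can choose $x^+$ and $x^-$ everywhere positive. Then $\alpha_\pm(x)\ge0$ for $x\ge0$, $\alpha_+(e_t)>0$, the number $w=\omega(x^+,x^-)$ is positive, and
$$\omega(x,x^-)=w\,\alpha_+(x),\qquad\omega(x,x^+)=-w\,\alpha_-(x).$$
\end{lemma}
\begin{proof}
By Lemma~\ref{Lem:pos}, the limits $\alpha_+(e_t)x^+$ and $-\alpha_-(e_t)x^-$ are non-negative. Since the $e_t$ span $V$, we can choose $x^\pm\ge0$. A non-negative eigenvector which vanishes at $t$ vanishes on $t+n\Z$, hence at all neighbours of $t$, hence everywhere. So $x^\pm>0$, and $\alpha_\pm(x)\geq0$ for $x\ge0$. The two formulas follow from the $\tau$-invariance of $\omega$ by passing to the limit. Finally $\alpha_+(e_t)\ge0$, and $w\,\alpha_+(e_t)=\omega(e_t,x^-)>0$ by \eqref{et}.
\end{proof}

\begin{lemma}\label{Lem:vertices}
Assume \eqref{no}, and let $s,\xi$ be as in Lemma~\ref{Lem:reg}.
\begin{enumerate}
\item We have $h'_s(x)\ge\omega(x,\xi)$ for all $x\in V$.
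\item There is a finite set $E\subset V$ of functions $\eta\ge-\xi$ such that, for each $x\ge0$ in $V$, we have $h'_s(x)=\omega(\eta,x)$ for some $\eta\in E$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p$ generic and $t\in\Gamma$, the number $(\partial'_sa_t)(p)$ is the exponent of $y'_s$ in the leading monomial of $y_t\in L'_s$. It is an integer between $-\xi(t)$ and $v'_{s+n}(y_t)$. Let $\eta_p\in V$ agree with $t\mapsto(\partial'_sa_t)(p)$ on $\Gamma\cap[1,n]$. There are only finitely many functions $\eta_p$. By \eqref{ham} and homogeneity, $h'_s=\omega(\eta_p,\cdot)$ near $\bar p$.

(1) If $p$ is close to $v'_s$, these exponents are the least possible, so $\eta_p=-\xi$. A convex function is bounded below by each of its linear pieces.

(2) Let $E$ consist of those $\eta_p$ that satisfy $\eta_p\ge-\xi$. Take $x\ge0$ and $N\ge n$. At a point $q$ with $\bar q=x+x^+/N$, all the $h_t$, $t\in\Gamma$, are positive. Choose a generic $p_N$ so close to $q$ that $h_t(p_N)>0$ for all $t\in\Gamma$ with $|t|\le N$, and so that $\bar p_N\to x$ as $N\to\infty$. Near $p_N$, the relations \eqref{trop} are linear for these $t$. Applying $\partial'_s$ to them gives
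$$\eta_{p_N}(t)=(\partial'_sa_t)(p_N)\ge-\xi(t)\qquad(t\in\Gamma,\ |t|\le N).$$
Some function $\eta$ equals $\eta_{p_N}$ for infinitely many $N$. It belongs to $E$, and $h'_s(x)=\omega(\eta,x)$ by continuity.
\end{proof}

\begin{proposition}\label{Prop:wild}
Assumption \eqref{no} fails if $\Gamma$ and $\Gamma'$ are of indefinite type and $\rho\le\rho'$.
\end{proposition}
\begin{proof}
Assume \eqref{no}. We compute $h'_s(v'_{s+kn})$ in both structures. For $k\in\Z$ put
$$G(k)=\omega'\big(e'_s,(\tau')^{k-1}e'_s\big),$$
where $\omega'$ is the form on the space $V'$ of additive functions on $\Gamma'$. Lemma~\ref{Lem:pos} and \eqref{et} for $\Gamma'$, together with Lemma~\ref{Lem:reg}, give
\begin{equation}\label{G}
G(k)=h'_s(v'_{s+kn})=h'_s(\tau^k\xi)\qquad(k\ge1).
\end{equation}
Since $\omega'$ is skew and $\tau'$-invariant, $G(2-k)=-G(k)$. By Lemma~\ref{Lem:eigen} for $\Gamma'$, there is $g>0$ with
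\begin{equation}\label{asym}
\lim_{k\to+\infty}(\rho')^{-k}G(k)=g,\qquad\lim_{k\to-\infty}(\rho')^{k}G(k)=-(\rho')^2g.
\end{equation}

By \eqref{G} and Lemma~\ref{Lem:vertices}(2), there is $\eta\ge-\xi$ such that
\begin{equation}\label{eq}
G(k)=\omega(\eta,\tau^k\xi)
\end{equation}
for infinitely many $k\ge1$. The right side is $O(\rho^k)$, so $\rho'=\rho$. The difference of the two sides of \eqref{eq} satisfies a linear recurrence. By the Skolem--Mahler--Lech theorem \cite{Lech}, it vanishes on an infinite arithmetic progression. As $\tau$ and $\tau'$ are invertible, it also vanishes on the continuation of this progression to negative $k$. Letting $k\to-\infty$ along it, we obtain from \eqref{asym} and Lemma~\ref{Lem:eigen}
$$-\rho^2g=\alpha_-(\xi)\,\omega(\eta,x^-)=w\,\alpha_-(\xi)\,\alpha_+(\eta)\ge-w\,\alpha_-(\xi)\,\alpha_+(\xi),$$
because $\xi\ge0$ and $\eta+\xi\ge0$.

On the other hand, Lemma~\ref{Lem:vertices}(1) gives $G(k)\ge\omega(\tau^k\xi,\xi)$ for $k\ge1$. Letting $k\to+\infty$, we get $g\ge w\,\alpha_+(\xi)\,\alpha_-(\xi)$. Thus $\rho^2g\le g$, which is impossible since $\rho>1$ and $g>0$.
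\end{proof}

\section{Isomorphisms between two cluster algebras}
\begin{proposition}\label{Prop:spread}
There is a bijection $\pi\colon\Gamma'\to\Gamma$ which preserves the arrows and satisfies $\pi(s+n)=\pi(s)+n$, $c_{\pi(r)\pi(s)}=c'_{rs}$ and $y'_s\sim y_{\pi(s)}$.
\end{proposition}
\begin{proof}
Let $S=\{(s,t)\in\Gamma'\times\Gamma\mid y'_s\sim y_t\}$. After exchanging the two structures if necessary, one of Propositions~\ref{Prop:tame} and~\ref{Prop:wild} applies. So $S$ is not empty.

Let $(s,t)\in S$. Then $v'_s=v_t$ by Lemma~\ref{Lem:common}, and Proposition~\ref{Prop:rec} gives
$$h_t(v'_{s+n})=h'_s(v'_s)=0,\qquad h_{t-n}(v'_{s-n})=h_t(v_t)=0.$$
Since $v'_{s\pm n}(y_t)=1$, relation \eqref{trop} yields $v'_{s\pm n}(y_{t\pm n})=-1$. Hence $(s\pm n,t\pm n)\in S$.

It follows that $1+\kappa'_sm'_s\sim1+\kappa_tm_t$, so $m'_s=\lambda m_t+\lambda_0$ with $\lambda\in K^*$, $\lambda_0\in K$. Some $p\in\calT$ has $p(m'_s)<0$, and in the chart $L_t$ this forces $\lambda_0=0$. Thus $m'_s\sim m_t$. By Lemma~\ref{Lem:basic}(2), each variable dividing $m'_s$ is, up to a scalar, a monomial with non-negative exponents in the variables dividing $m_t$, and conversely. Mutually inverse matrices of non-negative integers are permutation matrices. So $S$ matches the arrows $s\to j$ bijectively with the arrows $t\to r$, and $c'_{js}=c_{rt}$ for matching arrows. Shifting by $-n$, the same holds for incoming arrows. By connectedness, $S$ projects onto both $\Gamma'$ and $\Gamma$.

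If neither component is of finite type, Lemma~\ref{Lem:pos} shows that $S$ is the graph of a bijection $\pi$, and we are done. Otherwise one of them, and hence the other, carries only finitely many variables up to $\sim$, by \cite{FZ2}. By Lemma~\ref{Lem:pos} both are of finite type, so their Dynkin diagrams are trees. Start from one pair in $S$, define $\pi$ along the edges of the tree of $\Gamma'$ by the matching of arrows, and extend it by $\pi(s+n)=\pi(s)+n$. The variables at the ends of the arrows leaving a vertex lie in one cluster, so they are pairwise non-proportional. Therefore $\pi$ induces the above matching at every vertex. The induced map of Dynkin diagrams is a covering of a tree, hence an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Iso}]
By Lemma~\ref{Lem:basic}(2), $\calA^*=R^*$, and this group spans $R$ over $\kk$. So $\varphi(R')=R$. Identifying $\calA'$ with $\calA$ through $\varphi$, we get two structures on $A=\calA\otimes_RK$, of the same rank $n=\dim A$. Apply Proposition~\ref{Prop:spread} to each pair of components, and undo the renumbering of Section~\ref{Sec:form} where it was used. This gives an isomorphism $\pi\colon\Z B'\to\Z B$ with $\varphi(y'_t)=u_ty_{\pi(t)}$ and $u_t\in K^*$. The Laurent phenomenon for $\calA$ gives $u_t\in R$, and for $\calA'$ it gives $u_t^{-1}\in R$.

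The set $\pi(\{1,\dots,n\})$ is a slice. Take its seed as the initial seed of $\calA$, numbered by means of $\pi$. Changing the signs of the columns of the extended exchange matrix of $\calA'$ in some blocks does not affect its clusters. So we may assume that the two principal parts are equal. Then $\varphi(\hat y'_j)=\lambda_j\hat y_j$ with $\lambda_j\in R^*$. The element $\varphi(P'_j)/y_j$ of $\calA$ is a Laurent polynomial in the cluster mutated at $j$. Hence $1+\hat y_j$ divides $1+\lambda_j\hat y_j$, and $\lambda_j=1$.

By \cite[Corollary 6.3]{FZ4}, each cluster variable is the product of a unit, a Laurent monomial in the initial cluster, and a polynomial in the $\hat y_j$. The last two factors depend only on the principal part and on the sequence of mutations. So $\varphi$ sends each cluster to the corresponding cluster, up to units.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Aut}]
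Let $\varphi$ be an automorphism of $\calC(B)\otimes\kk$, and let $\pi$ be given by Theorem~\ref{Thm:Iso}. Then $\sigma_\pi^{-1}\varphi$ multiplies each $y_t$ by a scalar. As in the preceding proof it fixes the $\hat y_j$, so it belongs to $\mu_B$. Conversely, elements of $\mu_B$ fix the $\hat y_j$ and hence rescale every cluster variable. Thus $\mu_B$ is the group of automorphisms which rescale all the $y_t$, and it is normalized by $G_B$.

Suppose that $\sigma_\pi$ acts on $\calC(B)\otimes\kk$ as an element of $\mu_B$. Then $v_t(y_{\pi(t)})=-1$ for all $t$. By \eqref{trop}, these numbers do not depend on the field. So Lemma~\ref{Lem:common}, in characteristic $0$, gives $y_{\pi(t)}=\lambda y_t$ in $\calC(B)\otimes\Q$. The Laurent phenomenon over $\Z$ gives $\lambda=\pm1$. Cluster variables take positive values when $y_1=\dots=y_n=1$, so $\lambda=1$ and $\sigma_\pi=1$ in $G_B$. This proves the first assertion.

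An automorphism of $\calC(B)$ extends to $\calC(B)\otimes\Q$. An element of $\mu_B$ preserves $\calC(B)$ exactly when all $\lambda_i=\pm1$. This proves the second assertion.
\end{proof}

\begin{corollary}\label{Cor:Iso}
Let $B$, $B'$ be acyclic matrices without zero columns. The $\kk$-algebras $\calC(B)\otimes\kk$ and $\calC(B')\otimes\kk$ are isomorphic if and only if $B'$ is obtained from $B$ by mutations at sinks and sources, a renumbering, and changes of sign of some blocks.
\end{corollary}
\begin{proof}
These operations do not change the algebra. Conversely, if the algebras are isomorphic, then by Theorem~\ref{Thm:Iso} the matrix $B'$ is, up to the signs of its blocks, the exchange matrix of a slice of $\Z B$.
\end{proof}

\section{Cluster algebras of marked surfaces}
We keep the hypotheses of Theorem~\ref{Thm:Surf}. The extended exchange matrix has size $m\times n$ and principal part $B$. Frozen variables now count as coordinates, so the Laurent polynomial ring $L_\Sigma$ of a seed $\Sigma$ has $m$ variables over $\kk$. We use two known results.
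\begin{itemize}
\item[(a)] The algebra $U$ has a basis $(b_g)_{g\in\Z^m}$ containing all cluster monomials, with frozen exponents of either sign. For each seed $\Sigma$, the element $b_g$ is a Laurent monomial with exponent $g_\Sigma$ times a polynomial with constant term $1$ in the $\hat y_{\Sigma,j}$. The map $g\mapsto g_\Sigma$ is bijective, and it is the identity for the initial seed \cite[Theorem 1.2.1 and \S1.2]{Qin}.
\item[(b)] The union of the $g$-vector cones of $B$ is dense in $\R^n$ \cite[Theorem 1.2]{Yurikusa}. Reversing the orientation of the surface, the same holds for $B^T=-B$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{Thm:Surf}]
Let $L=U[1/f]$ be a Laurent polynomial ring. By \cite[Corollary 1.7 and Proposition 1.8]{BFZ}, $U$ is the intersection of the rings $L_\Sigma$ of the initial seed and its $n$ neighbours. So $U$ is a Krull domain, and each of its localizations at a prime of height one is a localization of one of these rings. The forms $\Omega_{L_\Sigma}$ all agree up to sign, and are therefore regular on $\Spec L$. By Lemma~\ref{Lem:tori}, $L$ and all the $L_\Sigma$ have the same space $\calT$ of degree functions.

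Let $C_\Sigma\subset\calT$ be the open set where $p(\hat y_{\Sigma,j})<0$ for all $j$. The map $p\mapsto(-p(\hat y_j))_j\in\R^n$ is linear and surjective in the initial chart. Under a mutation of the initial seed, it changes by the transformation rule for the $g$-vectors of $B^T$ \cite[Conjecture 7.12]{FZ4}, proved in \cite{DWZ}. So the sets $C_\Sigma$ are the preimages of the open $g$-vector cones of $B^T$. By (b), their union is dense in $\calT$.

Let $z\in U$ be a monomial of $L$, and write $z=\sum\lambda_gb_g$. For generic $p\in C_\Sigma$, the $b_g$ have distinct leading monomials in $L_\Sigma$, by (a). Hence $p(b_g)\le p(z)$ whenever $\lambda_g\ne0$. By density, this inequality holds on all of $\calT$. In the chart $L$, it says that $z$ is the only monomial of $b_g$. Thus $z$ is proportional to a basis element.

The element $f$ is a unit of $L$, hence a scalar times a monomial. Multiplying the coordinates of $L$ by a large power of $f$, we obtain monomials $z_1,\dots,z_m$ of $L$ which lie in $fU$ and have linearly independent exponents. Every non-trivial product $z$ of the $z_i$ satisfies $U[1/z]=L$ and is proportional to some $b_g$. Here $g$ is the leading exponent of $z$ at a fixed generic point of the initial set $C_\Sigma$. So $g$ is additive in $z$, and the vectors $g$ of $z_1,\dots,z_m$ are linearly independent.

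By (b), we can choose $z$ so that the first $n$ entries of $g$ lie in the interior of a $g$-vector cone of $B$. The $g$-vectors of a cluster form a basis of $\Z^n$ \cite{DWZ}. So $b_g$ is a cluster monomial of some seed $\Sigma$, in which every mutable variable occurs. Therefore $L=U[1/b_g]=L_\Sigma$.

An automorphism of $U$ thus carries each $L_\Sigma$ onto some $L_{\Sigma'}$. As in Lemma~\ref{Lem:basic}(2), the monoid $(U\cap L_\Sigma^*)/U^*$ is freely generated by the mutable variables of $\Sigma$. The last assertion follows.
\end{proof}

\end{document}
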